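\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{qn}[theorem]{Question}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\av}{\operatorname{av}}
\newcommand{\lap}{\lessapprox}
\newcommand{\gap}{\gtrapprox}

\begin{document}

\title[Hilbert space compression versus $L_p$-compression]{Hilbert space compression versus $L_p$-compression of finitely generated groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20F65; Secondary 20F69, 20E06, 46B85}
\keywords{Compression exponents, Markov type, metric cotype, amalgamated products, solvable groups.}

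\begin{abstract}
For every $p>2$ we determine the pairs $(a,b)$ that occur as the Hilbert space compression and the $L_p$-compression of a finitely generated group. They are the pairs with $0\le a\le b\le 1$ such that either $b\le\frac12$ or $a\ge b(b-\frac12)/(b-\frac1p)$. In particular, $L_p$-compression above $\frac12$ forces positive Hilbert space compression, and $\frac12$ is the best threshold. We also construct a finitely generated solvable group that has Hilbert space compression $0$ and positive $L_p$-compression for all $p>2$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Compression exponents}
Guentner and Kaminker \cite{GK} introduced a numerical measure of how well a group embeds into a Hilbert space, and showed that a group is exact as soon as this number exceeds $\frac12$. The same definition can be made with any Lebesgue space as the target.

\begin{definition}
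Let $X$ be a countable metric space whose nonzero distances are at least $1$. Its \emph{$L_p$-compression} $\alpha_p(X)$ is the supremum of the numbers $\alpha\in[0,1]$ for which there are a Lipschitz map $f\colon X\to L_p$ and $c>0$ with $\|f(x)-f(y)\|\ge c\,d(x,y)^\alpha$ for all $x\ne y$. The number $\alpha_2(X)$ is the \emph{Hilbert space compression}.
\end{definition}

For a finitely generated group one uses any word metric. Since $L_p$ contains a Hilbert space isometrically, $\alpha_2\le\alpha_p$. Also $\alpha_p(G\times H)=\min\{\alpha_p(G),\alpha_p(H)\}$.

The values of a single exponent are well understood. Arzhantseva, Dru\c tu and Sapir \cite{ADS} constructed, for each $b\in[0,1]$, a finitely generated group $G_b$ with
\begin{equation}\label{ads}
\alpha_p(G_b)=b\qquad\text{for all }1<p<\infty .
\end{equation}
Austin \cite{Au} found an amenable group all of whose exponents vanish (see also \cite{OO}), and Brieussel and Zheng \cite{BZ} obtained amenable groups satisfying (\ref{ads}).

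\subsection{Comparing two exponents}
For $p\le2$ a snowflake of $L_p$ embeds into a Hilbert space, so $\alpha_p\le\frac2p\alpha_2\le2\alpha_2$. For $p>2$ there is no such argument, because $L_p$ has no coarse embedding into a Hilbert space \cite{MN}.

The first amenable groups with $\alpha_p>\alpha_2$ for $p>2$ appear in \cite{BZ}: there is a $3$-step solvable group with $\alpha_2=\frac23$ and $\alpha_p\ge\frac{3p-4}{4p-5}$. This bound exceeds $\alpha_2$ by less than $\frac1{12}$. It leaves open how far apart the two exponents can be, and in particular whether $\alpha_p\le2\alpha_2$ for all amenable groups and all $p$ (cf.\ the open problems at the end of \cite{BZ}).

In the opposite direction, Naor and Ren \cite{NR} embed every $n$-point subset of $L_p$ into a Hilbert space with distortion $(\log n)^{1/2+o(1)}$. We know of no earlier lower bound for $\alpha_2$ in terms of $\alpha_p$, $p>2$, valid for all groups.

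\subsection{Main results}
For $p>2$ put
$$\tau_p(b)=0\quad\text{if }0\le b\le\tfrac12,\qquad
\tau_p(b)=b\,\frac{b-1/2}{b-1/p}\quad\text{if }\tfrac12\le b\le1 .$$
This function is continuous, and strictly increasing on $[\frac12,1]$.

\begin{theorem}[see Proposition \ref{lower} and Theorem \ref{pairs}]\label{main1}
Let $p>2$ and $a,b\in[0,1]$. There is an infinite finitely generated group $G$ with $\alpha_2(G)=a$ and $\alpha_p(G)=b$ if and only if
$$\tau_p(b)\le a\le b .$$
\end{theorem}

\begin{cor}
Let $p>2$. Every finitely generated group satisfies $\alpha_p\le\alpha_2+\frac12$. If $\alpha_p=1$, then $\alpha_2\ge\frac{p}{2p-2}$. Both bounds are attained.
\end{cor}

Amenability does not make the two exponents comparable.

\begin{theorem}[see Theorem \ref{solv}]\label{main2}
There is a finitely generated solvable group $G$, of derived length at most $3$, with $\alpha_2(G)=0$ and $\alpha_p(G)>0$ for every $p>2$.
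\end{theorem}

For amenable groups $\alpha_p$ equals its equivariant version \cite[Theorem 9.1]{NP}. So Theorem \ref{main2} also holds for equivariant compression.

\subsection{Plan of the proofs}
The inequality $\alpha_2\ge\tau_p(\alpha_p)$ is proved in Section \ref{s2}. Markov type, which was first applied to compression in \cite{ANP}, gives a slowly varying partition of unity whose pieces are bounded in $L_p$. We then apply the Mazur map on each piece, as is done for finite sets in \cite{BG,NR}.

Section \ref{s3} contains the main construction. It is a lattice $\Z^I$ with a distinguished set of short vectors, modelled on a positional number system. The carry rule is a sparse form of the metric cotype inequality \cite{MN}, which was used to bound compression in \cite{BZ}. Applied many times, it shows that a Hilbert space sees the leading digits as short. A space $L_p$ sees them as long, and a rounding argument describes all the vectors that it sees as short.

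In Section \ref{s4} we embed an abelian group with a length function into a finitely generated group without changing its exponents. As in \cite{ADS}, involutions are identified with long conjugates of one involution in an amalgamated product. The coding of the elements by words follows Olshanskii \cite{Ol}. Sections \ref{s5} and \ref{s6} apply all this to rescaled copies of the lattices. The solvable group is generated with the help of one function of infinite support, in the manner of \cite{NN,OO}.

We write $X\lesssim Y$ if $X\le CY$, where $C$ depends only on data fixed at that point. Direct sums of maps into $L_p$ are $\ell_p$-sums, so they again take values in $L_p$.

\section{Embeddings of graphs of bounded degree}\label{s2}

We use the Markov type $2$ property of $L_p$.

\begin{theorem}[\cite{NPSS}]\label{markov}
Let $p\ge2$, let $(Z_t)$ be a stationary reversible Markov chain on a finite set, and let $f$ be a map from this set to $L_p$. Then
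$$\E\|f(Z_t)-f(Z_0)\|^2\le16p\,t\,\E\|f(Z_1)-f(Z_0)\|^2 .$$
\end{theorem}

Fix $p>2$, a connected graph $X$ of bounded degree, and a $1$-Lipschitz map $f\colon X\to L_p$ with $\|f(x)-f(y)\|\ge c\,d(x,y)^\alpha$, where $\frac12<\alpha\le1$.

\begin{lemma}\label{partition}
Let $R$ be large and put $\epsilon=R^{1/\alpha-2}\log^3R$. On every finite connected subgraph $Y$ with at least one edge there are finitely many functions $\phi_i\ge0$ such that:
\begin{itemize}
\item[(1)] $\sum_i\phi_i^2=1$;
\item[(2)] each $\phi_i$ is supported in a set $U(x_i)=\{y\in Y:\|f(y)-f(x_i)\|\le R\}$;
\item[(3)] $\sum_i(\phi_i(x)-\phi_i(y))^2\le8\epsilon$ for every edge $xy$ of $Y$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $w$ be a symmetric probability measure on the oriented edges of $Y$ and let $\pi$ be its marginal. Let $(Z_t)$ be the stationary chain for which $(Z_0,Z_1)$ has law $w$.

Take $t=2^k$. Any interval $[0,s]$ with $s\le t$ is a union of dyadic intervals of distinct lengths. For each length, bound the largest increment of $f(Z)$ by the $\ell_2$-sum of all the increments, and apply Theorem \ref{markov}. This gives
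$$\E\max_{s\le t}\|f(Z_s)-f(Z_0)\|^2\le16p(k+1)^2t .$$
So we can choose $t\asymp R^2/\log^2R$ such that, with probability at least $\frac34$, the chain stays in $U(Z_0)$ until time $t$.

Each set $U(x)$ has at most $K=\exp(CR^{1/\alpha})$ points. Hence
$$\E\frac{\pi(U(Z_0))}{\pi(Z_0)}\le\sum_x\pi(U(x))=\sum_y\pi(y)|U(y)|\le K .$$
By Markov's inequality there is $x$ with $0<\pi(U(x))\le4K\pi(x)$ such that the chain started at $x$ stays in $U(x)$ until time $t$ with probability at least $\frac12$.

Let $Q$ be the transition operator restricted to $U=U(x)\cap\operatorname{supp}\pi$. It is self-adjoint on $\ell_2(U,\pi)$ and has nonnegative entries. Therefore its norm $\theta$ is an eigenvalue with an eigenfunction $\phi\ge0$, which we extend by zero. From
$$\tfrac12\pi(x)\le\langle1_x,Q^t1_U\rangle\le2\theta^t\sqrt K\,\pi(x)$$
we get $1-\theta\le t^{-1}\log(4\sqrt K)<\epsilon$. This means that the function
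$$D_\phi(y,z)=\epsilon\bigl(\phi(y)^2+\phi(z)^2\bigr)-\bigl(\phi(y)-\phi(z)\bigr)^2$$
on the edges has positive mean with respect to $w$.

Since $w$ was arbitrary, the separation theorem shows that the convex cone generated by the functions $D_\phi$ contains a strictly positive function. Thus there is a finite family $\xi=(\phi_i)$ satisfying (2) with
$$\|\xi(y)-\xi(z)\|_2^2<\epsilon\bigl(\|\xi(y)\|_2^2+\|\xi(z)\|_2^2\bigr)$$
on every edge. As $\epsilon<1$, no $\xi(y)$ vanishes. Replacing $\xi(y)$ by $\xi(y)/\|\xi(y)\|_2$ gives (1) and (3).
\end{proof}

\begin{proposition}\label{lower}
For every $p>2$ and every connected graph $X$ of bounded degree, $\alpha_2(X)\ge\tau_p(\alpha_p(X))$.
\end{proposition}

\begin{proof}
It suffices to prove $\alpha_2(X)\ge\tau_p(\alpha)$ for $f$ and $\alpha$ as above. By pointwise estimates and H\"older's inequality, the Mazur map $M(u)=\operatorname{sign}(u)|u|^{p/2}$ satisfies
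$$2^{1-p/2}\|u-v\|_p^{p/2}\le\|M(u)-M(v)\|_2\le\tfrac p2(\|u\|_p+\|v\|_p)^{p/2-1}\|u-v\|_p .$$
Given a large $r$, put $s=cr^\alpha$ and define $R$ by $R^{p/2-1/(2\alpha)}=s^{p/2}$. Let $\gamma$ be a map from $L_2$ to the unit sphere of a Hilbert space with $\langle\gamma(u),\gamma(v)\rangle=\exp(-\|u-v\|^2/s^p)$. It is $\sqrt2s^{-p/2}$-Lipschitz. With $Y$ and $\phi_i$ as in Lemma \ref{partition}, put
$$\Phi_r(x)=\bigoplus_i\phi_i(x)\,\gamma\bigl(M(f(x)-f(x_i))\bigr).$$
These are unit vectors. If $d(x,y)\ge r$, then $\langle\Phi_r(x),\Phi_r(y)\rangle\le\exp(-2^{2-p})$. If $xy$ is an edge of $Y$, then
$$\|\Phi_r(x)-\Phi_r(y)\|\lesssim\sqrt\epsilon+R^{p/2-1}s^{-p/2}\lesssim R^{1/(2\alpha)-1}\log^{3/2}R=r^{-\tau_p(\alpha)+o(1)} .$$
The estimates do not depend on $Y$. Exhausting $X$ and taking a pointwise limit of the Gram kernels, we obtain a map $\Phi_r$ on $X$ with the same properties.

Let $\beta<\tau_p(\alpha)$ and fix a vertex $x_0$. The map
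$$x\mapsto\delta_x\oplus\bigoplus_{j\ge j_0}2^{j\beta}\bigl(\Phi_{2^j}(x)-\Phi_{2^j}(x_0)\bigr)$$
is Lipschitz, and sends $x,y$ to points at distance $\gtrsim d(x,y)^\beta$.
\end{proof}

\section{Embeddings of lattices}\label{s3}

\begin{notation}
Let $m$ be a large power of $2$, and put
$$q=m^2,\qquad L=m,\qquad n=q^L .$$
We write $X\lap Y$ if $X\le\exp(O(m\log\log m))\,Y$. The factor here is $n^{o(1)}$, and it absorbs $q^{O(1)}$ and $(\log q)^{O(L)}$.

Let $\T=\R/\Z$ and $[q]=\{1,\dots,q\}$. For a vector $\theta$ with entries in $\R$ or $\T$, consider the distances from its entries to $\Z$. We denote their $\ell_p$-norm by $|\theta|_{\T,p}$, and the mean of their squares by $\av(\theta)$.
\end{notation}

We need two matrices. The first gives a metric cotype inequality with few sign vectors.

\begin{lemma}\label{B}
For some $\kappa=O(\log q)$ there is a $\kappa q\times q$ matrix $B$ with entries in $\{0,\pm1\}$ such that its first $q$ rows form the identity matrix, $\|B\|_{2\to2}\lesssim m\sqrt\kappa$, and
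$$\av(m\theta)\lesssim\av(B\theta)\qquad\text{for all }\theta\in\T^q .$$
\end{lemma}

\begin{proof}
Choose the remaining entries independently, equal to $0,1,-1$ with probabilities $\frac12,\frac14,\frac14$. The norm bound holds with high probability \cite[Theorem 4.4.5]{Ve}. A random row $\varepsilon$ satisfies
$$\E\cos(2\pi\varepsilon\cdot\theta)=\prod_j\cos^2(\pi\theta_j)\le\exp(-4|\theta|_{\T,2}^2).$$
So, for a fixed $\theta$ with $|\theta|_{\T,2}\ge\frac18$, Hoeffding's inequality gives $\av(B\theta)\gtrsim1$ except with probability $e^{-c\kappa q}$. If $\kappa/\log q$ is a large constant, this holds simultaneously for all such $\theta$ among the $q^{2q}$ points of $(q^{-2}\Z/\Z)^q$. Rounding to this grid changes each entry of $B\theta$ by at most $1/q$. Hence $\av(B\theta)\gtrsim1$ whenever $|\theta|_{\T,2}\ge\frac14$.

If $0<|\theta|_{\T,2}<\frac14$, choose an integer $k$ with $\frac14\le k|\theta|_{\T,2}\le\frac12$. Then $|k\theta|_{\T,2}=k|\theta|_{\T,2}$, and so $\av(B\theta)\ge k^{-2}\av(Bk\theta)\gtrsim|\theta|_{\T,2}^2$. In all cases
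$$\av(B\theta)\gtrsim\min\{1,|\theta|_{\T,2}^2\}\ge\av(m\theta).\qedhere$$
\end{proof}

The second matrix generates a sparse binary code.

\begin{lemma}\label{S}
Fix $\delta\in(0,1)$. For large $N$ there is a matrix $S$ with $N$ rows, $\lfloor N/\log^2N\rfloor$ columns and nonnegative integer entries, with row and column sums at most $\log^3N$, such that:
\begin{itemize}
\item[(1)] for every integer vector $\theta$, the proportion of odd entries in $S\theta$ is at least a quarter of that in $\theta$;
\item[(2)] no sum of at most $N^{1-\delta}$ rows is congruent modulo $2$ to a coordinate vector.
\end{itemize}
\end{lemma}

\begin{proof}
Fix an odd $d>16/\delta$, and let each row be a sum of $d$ independent, uniformly chosen coordinate vectors. The bound on column sums holds with high probability by Chernoff's inequality.

Suppose that $\theta$ has $k\ge1$ odd entries, forming a proportion $\rho$. Each entry of $S\theta$ is odd with probability $\frac12(1-(1-2\rho)^d)\ge\rho/2$. So (1) fails for $\theta$ with probability at most $e^{-\rho N/16}\le e^{-k\log^2N/16}$. Modulo $2$ there are at most $N^k$ such vectors.

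Suppose that $k\le N^{1-\delta}$ distinct rows violate (2). Then at least $(dk-1)/2\ge dk/4$ of the $dk$ random choices in them repeat an earlier choice. This has probability at most $2^{dk}(N^{-\delta/2})^{dk/4}$, and there are at most $N^k$ sets of rows. Both union bounds, summed over $k$, tend to zero.
\end{proof}

We now define the lattice. Let $M=\Z/2\wr\Z/\ell$, where $\ell=L\log_2q$. Let $g_1,\dots,g_q\in M$ be the elements that write a binary word on the first $\log_2q$ lamps and then shift by $\log_2q$. For each $t\le L$ the $q^t$ products $g_{i_1}\cdots g_{i_t}$ are distinct. Also $|M|=\ell n$, and $M$ has diameter $O(\ell)$ with respect to the standard generators. Put
$$I_u=[\kappa]^u\times M\times[q],\qquad0\le u\le L .$$
Index the rows of $B$ by $[\kappa]\times[q]$. For $1\le u\le L$ define $B_u\colon\R^{I_{u-1}}\to\R^{I_u}$ by
$$(B_u\theta)(as,\,gg_i,\,i)=\sum_jB_{(s,i),j}\,\theta(a,g,j),\qquad a\in[\kappa]^{u-1},\ s\in[\kappa].$$
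After a permutation of its rows, $B_u$ is block diagonal with all blocks equal to $B$.

We add a top layer $I_{-1}=J$ and a matrix $B_0=S\colon\R^J\to\R^{I_0}$. Here $S$ is either the matrix of Lemma \ref{S} with $N=|I_0|$, or the identity matrix with $J=I_0$. Property (1) of that lemma holds in both cases. We set $B_{-1}=B_{L+1}=0$.

Let $I$ be the disjoint union of $I_{-1},\dots,I_L$, so that $n\le|I|\lap n$. Let $A=\Z^I$, with standard basis $(e_i)$. The component of a vector $x$ on $I_u$ is denoted by $x_u$. Put $m_{-1}=2$ and $m_u=m$ for $u\ge0$, and define
$$v_i=m_ue_i-B_u^Te_i\quad(i\in I_u),\qquad V=\{v_i:i\in I\}\cup\{e_i:i\in I_L\}.$$
The vectors $v_i$ form a triangular basis of $\R^I$. Write $x=\sum_i\phi_i(x)v_i$. The coordinates satisfy
\begin{equation}\label{carry}
m_u\phi_u(x)=x_u+B_{u+1}^T\phi_{u+1}(x).
\end{equation}
Since $\|B_u\|_{2\to2}\lesssim m\sqrt\kappa$ for $u\ge1$, it follows that
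\begin{equation}\label{l2}
\|\phi(x)\|_2\lap\|x\|_2 .
\end{equation}

Fix $p>2$. Put $c_u=q^{(L-u)(1/2-1/p)}$ and
$$\cN(x)=\|x\|_2+\Bigl(\sum_uc_u^p\,|\phi_u(x)|_{\T,p}^p\Bigr)^{1/p}.$$
This is a length function on $A$. Send $x$ to the pair consisting of $x\in\ell_2$ and the vector with coordinates $c_u(\exp(2\pi\sqrt{-1}\,\phi_i(x))-1)$, $i\in I_u$. This gives a map $\Psi\colon A\to L_p$ with $\Psi(0)=0$ and
\begin{equation}\label{Psi}
\|\Psi(x)-\Psi(y)\|\asymp\cN(x-y),
\end{equation}
where the constants do not depend on $m$.

\begin{lemma}\label{lattice}\strut
\begin{itemize}
\item[(a)] We have $\cN(v)\lap1$ for $v\in V$, $\cN(x)\lap n^{1/2-1/p}\|x\|_2$ for $x\in A$, and $\cN(e_j)\ge\frac12n^{1/2-1/p}$ for $j\in J$.
\item[(b)] Every $x\in A$ can be written as $x=\sum_ik_iv_i+x'$, with $k_i\in\Z$, so that
$$\sum_i|k_i|+\|x'\|_1\lap\cN(x)^2,\qquad\text{and}\quad x'_u=0\ \text{unless}\ c_u\lap\cN(x).$$
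\item[(c)] Let $f$ be a Lipschitz map from $A$ to a Hilbert space with $\|f(x+v)-f(x)\|\le1$ for all $x\in A$ and $v\in V$. Then $\|f(x+e_j)-f(x)\|\lap1$ for some $x\in A$ and $j\in J$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The vector $\phi(v_i)$ is integral, so $\cN(v_i)=\|v_i\|_2\lap1$. Let $k\in I_L$ and $u\ge0$, and put $t=L-u$. By (\ref{carry}),
$$\phi_u(e_k)=m^{-t-1}B_{u+1}^T\cdots B_L^Te_k .$$
Expanding the product gives $q^t$ terms, each in $\{0,\pm1\}$. They lie in different coordinates, because the products of $t$ elements $g_i$ are distinct. Hence
$$c_u\|\phi_u(e_k)\|_p\le c_u\,m^{-t}q^{t/p}=1 .$$
Also $\phi_{-1}(e_k)=\frac12S^T\phi_0(e_k)$. Thus $\cN(e_k)\lap1$. The second claim follows from (\ref{l2}), and the third from $\phi(e_j)=\frac12e_j$.

(b) Let $k_i$ be an integer nearest to $\phi_i(x)$, and put $\psi_i=\phi_i(x)-k_i$. Then $|k_i|\le4\phi_i(x)^2$, so $\sum|k_i|\lap\|x\|_2^2$ by (\ref{l2}). The vector $x'=\sum\psi_iv_i$ is integral. Therefore
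$$\|x'\|_1\le\|x'\|_2^2\lap\|\psi\|_2^2\le\|\phi(x)\|_2^2\lap\|x\|_2^2 .$$
Finally, $x'_u=m_u\psi_u-B_{u+1}^T\psi_{u+1}$ and $\|\psi_u\|_\infty\le\cN(x)/c_u$ for all $u$. So $\|x'_u\|_\infty\lap\cN(x)/c_u$, and a nonzero integer vector has norm at least $1$.

(c) We first treat a character $\theta\in\T^I$ of $A$. For $i\in I_u$, the number $\theta\cdot v_i$ is the $i$-th entry of $m_u\theta_u-B_u\theta_{u-1}$. Put
$$\eta(\theta)=\av(\theta_L)+\sum_{u=-1}^L\av\bigl((\theta\cdot v_i)_{i\in I_u}\bigr).$$
Applying Lemma \ref{B} to each block, we get, for $1\le u\le L$,
$$\av(m\theta_{u-1})\lesssim\av(B_u\theta_{u-1})\le2\av(m\theta_u)+2\eta(\theta).$$
Since $\av(m\theta_L)\le m^2\eta(\theta)$, iteration gives $\av(m\theta_0)\lap\eta(\theta)$. Hence $\av(S\theta_{-1})\lap\eta(\theta)$.

Let $\theta'$ be a point of $(\frac12\Z/\Z)^J$ nearest to $\theta_{-1}$. Then $\av(\theta_{-1}-\theta')=\frac14\av(2\theta_{-1})\le\eta(\theta)$. By Lemma \ref{S}(1), $\av(\theta')\le4\av(S\theta')\lap\eta(\theta)$. We conclude that
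\begin{equation}\label{char}
\av(\theta_{-1})\lap\eta(\theta).
\end{equation}

Now let $\omega(y)$ be an invariant mean, over $x\in A$, of $\|f(x+y)-f(x)\|^2$. This function is conditionally negative definite. By the theorems of Schoenberg and Bochner, for $t>0$ the function $e^{-t\omega}$ is the Fourier transform of a probability measure on $\T^I$. The squared distance from $s$ to $\Z$ is comparable to $1-\cos2\pi s$. Integrate (\ref{char}) against this measure, divide by $t$, and let $t\to0$. The result is
$$\frac1{|J|}\sum_{j\in J}\omega(e_j)\lap\max_{v\in V}\omega(v)\le1 .\qedhere$$
\end{proof}

\section{Embeddings into finitely generated groups}\label{s4}

All length functions in this section are at least $1$ on nontrivial elements.

\begin{proposition}\label{embed}
Let $A$ be a countable abelian group with a length function $|\cdot|$ whose balls grow at most exponentially. Then $A$ embeds bi-Lipschitzly as a subgroup of a finitely generated group $G$ with $\alpha_p(G)=\alpha_p(A)$ for all $p\ge2$.
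\end{proposition}

Let $H=A\rtimes\{\pm1\}$, where $(a,1)$ has length $|a|$ and the involution $h_a=(a,-1)$ has length $|a|+1$. Clearly $\alpha_p(H)=\alpha_p(A)$.

Let $F$ be the free group on $s_0,s_1,t$. By Kraft's inequality there are nonempty positive words $\pi_a$ in $s_0,s_1$, $a\in A$, of length $\lesssim|a|+1$, none of which is a prefix of another. Put $\ell_a=\lceil|a|\rceil+1$ and $\omega_a=\pi_at^{\ell_a}\bar\pi_a$, where the bar denotes reversal.

Consider the groups $Y_1=\Z/2*F$ and $Y_2=H*F$, with the free product length functions. Each has the form $Y=K*F$. Let $k_a\in K$ be the generator of $\Z/2$ in the first case, and $h_a$ in the second. The elements $\sigma_a=\omega_ak_a\omega_a^{-1}$ lie in distinct factors of the free product $N=*_{z\in F}\,zKz^{-1}$. So in both cases they generate a copy of $E=*_{a\in A}\Z/2$. Define
$$G=Y_1*_EY_2 .$$
This group is generated by $\Z/2$ and the two copies of $F$, and $h_a$ has word length $\lesssim|a|+1$. Hence the word metric is equivalent to the largest left invariant metric $d$ for which both inclusions $Y_i\to G$ are $1$-Lipschitz. We use $d$.

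Let $T$ be the Cayley tree of $E$, in which $e$ and $e\sigma_a$ are joined by an edge of length $2\ell_a$. On $E$, the metrics of $Y_1$ and $Y_2$ are both $\lesssim d_T$.

\begin{lemma}\label{retract}
For $Y=Y_1,Y_2$ there is a $1$-Lipschitz map $\rho\colon Y\to T$ that is the identity on $E$, and is constant on every coset $gK$ and on every coset $gE\ne E$.
\end{lemma}

\begin{proof}
Write $g=nz$ with $n\in N$ and $z\in F$. Let $e(n)\in E$ be the longest prefix of the normal form of $n$ all of whose letters are among the $\sigma_a$. Suppose that the reduced word $z$ begins with $\pi_at^j$, where $j\ge0$ is maximal. Then $\rho(g)$ is the point on the edge from $e(n)$ to $e(n)\sigma_a$ at distance $\min\{j,\ell_a\}$ from $e(n)$. If $z$ begins with no $\pi_a$, put $\rho(g)=e(n)$. A generator of $F$ moves $\rho$ by at most $1$.

Multiplying $n$ on the right by a letter from $yKy^{-1}$ changes $e(n)$ only if $y=\omega_a$ for some $a$, and then only to $e(n)\sigma_a$. Such a change does not affect $\rho(nz)$ if $z$ begins with $\pi_at^{\ell_a}$, because $\rho(nz)$ is then the midpoint of the edge.

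Multiplying $g$ by an element of $K$ corresponds to $y=z$, so it preserves $\rho$. Multiplying $g$ by $\sigma_{a'}$ corresponds to $y=z\omega_{a'}$. If $z\ne1$ and $y=\omega_a$, then $a\ne a'$. The cancellation in $z=\omega_a\omega_{a'}^{-1}$ stops inside $\bar\pi_a$, so again $\rho$ is preserved. If $z=1$ and $n\notin E$, then $n$ contains a letter that is not among the $\sigma_a$, and multiplication by $\sigma_{a'}$ preserves $e(n)$.
\end{proof}

The next lemma applies to $G$. It also applies to any free product of two countable groups with length functions; in that case $E$ is trivial and $T$ is a point.

\begin{lemma}\label{amalgam}
The factors $Y_i$ are undistorted in $Y_1*_EY_2$. Let $\beta,\gamma\in(0,1]$, and let $\psi_i\colon Y_i\to L_p$ be Lipschitz maps. Suppose that $\|\psi_i(x)-\psi_i(y)\|\gtrsim d(x,y)^\beta$ for all $x,y$, and that $\|\psi_i(x)-\psi_i(y)\|\gtrsim d_T(1,x^{-1}y)^\gamma$ whenever $x^{-1}y\in E$. Then $\alpha_p(Y_1*_EY_2)\ge\beta\gamma$.
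\end{lemma}

\begin{proof}
Call the left cosets of $Y_1$ and $Y_2$ \emph{blocks}, and those of $E$ \emph{gates}. They are the vertices and edges of the Bass--Serre tree, which we root at $Y_1$. Every other block $Y$ has a parent $Y^+$ and an \emph{entrance} $P_Y=Y\cap Y^+$. A map on the group is Lipschitz if it is uniformly Lipschitz on the blocks.

Each gate $P$ is the vertex set of a copy $T_P$ of $T$. Translate the retractions of Lemma \ref{retract} to the two blocks containing $P$. They are constant on all the other gates in these blocks. So they extend to a $1$-Lipschitz map $\rho_P$ from the group to $T_P$ that is constant on every other block.

Let $\psi$ be a Lipschitz map from a block $Y$ to a normed space. For a gate $P\subset Y$, let $\psi^P$ be the extension of $\psi|_P$ to $T_P$ that is affine on edges. Extend $\psi$ to the whole group by using $\psi^P\circ\rho_P$ beyond each gate $P\subset Y$. This extension is Lipschitz, and constant on every block that is neither $Y$ nor adjacent to $Y$. Applying it to the length function of $Y_i$ proves the first claim.

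For each block $Y$ let $\psi_Y$ be a translate of the appropriate $\psi_i$. The quotient $T_P/P$ is a wedge of circles. Embed it bi-Lipschitzly into $\ell_p$, using a separate plane for each circle, and let $\chi_P\colon T_P\to\ell_p$ be the induced map vanishing on $P$. On a block $Y$ with entrance $P$ define
$$\Phi_Y=(\psi_Y-\psi_Y^P\circ\rho_P)\oplus(\chi_P\circ\rho_P).$$
On the root put $\Phi_Y=\psi_Y$. Extend these maps as above, and let $\Phi=\bigoplus_Y\Phi_Y$.

The map $\Phi_Y$ vanishes on every block other than $Y$ and its descendants. On $Y$ only the summands $\Phi_Y$ and $\Phi_{Y^+}$ vary, so $\Phi$ is Lipschitz. The restriction of $\Phi_{Y^+}$ to $Y$ is a Lipschitz function of $\rho_{P_Y}$. On $P_Y$ its first component is $\psi_{Y^+}$ plus a constant.

\emph{Step 1. If $x,y$ lie in one block $Y$ and $\|\Phi(x)-\Phi(y)\|\le D$, where $D\ge1$, then $d(x,y)\lesssim D^{1/(\beta\gamma)}$.}

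This is clear for the root. Otherwise let $P=P_Y$. The summand $\chi_P$ shows that $\rho_P(x)$ and $\rho_P(y)$ are either within $O(D)$ of each other, or within $O(D)$ of points $e,e'\in P$. In the second case the summand $\Phi_{Y^+}$ gives $\|\psi_{Y^+}(e)-\psi_{Y^+}(e')\|\lesssim D$, so $d_T(e,e')\lesssim D^{1/\gamma}$. In both cases $d_T(\rho_P(x),\rho_P(y))\lesssim D^{1/\gamma}$. The first component of $\Phi_Y$ now gives $\|\psi_Y(x)-\psi_Y(y)\|\lesssim D^{1/\gamma}$, as required.

\emph{Step 2. If $x$ lies in a block $Y$ with entrance $P$ and $\|\Phi_Y(x)\|\le D$, where $D\ge1$, then there is $e\in P$ with}
$$d_T(\rho_P(x),e)\lesssim D,\qquad\|\Phi(x)-\Phi(e)\|\lesssim D,\qquad d(x,e)\lesssim D^{1/(\beta\gamma)} .$$

Take $e$ nearest to $\rho_P(x)$. The first bound comes from $\chi_P$. The second follows because $\Phi_Y(e)=0$ and $\Phi_{Y^+}$ is a Lipschitz function of $\rho_P$ on $Y$. The third is Step 1. We say that $x$ \emph{climbs} to $e$.

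\emph{Step 3. Distant blocks.}
Fix $R=2^j$, $j\ge1$. Moving away from the root, mark a non-root block $Y$ if it has no marked ancestor, or if $P_Y$ is at distance at least $R$ from the entrance of its nearest marked ancestor. For a marked block $Y$ put $\xi_Y(g)=\min\{d(g,P_Y),R\}$ on $Y$ and its descendants, and $\xi_Y=0$ elsewhere.

On a given block, only the function of the nearest marked block at or above it can vary: those of higher marked blocks equal $R$ there. So $\Xi_j=(\xi_Y)_Y$ is a $1$-Lipschitz map to $\ell_p$, and $\Xi=\bigoplus_jj^{-1}\Xi_j$ is Lipschitz.

Given $g$ and $h$, put $D=2+\|\Phi(g)-\Phi(h)\|+\|\Xi(g)-\Xi(h)\|$. Choose $R=2^j\lesssim D\log D$ with $R/j>D$. Choose blocks containing $g$ and $h$, and let $Z_0$ be their last common ancestor. We claim that there is $g'\in Z_0$ with
$$\|\Phi(g)-\Phi(g')\|\lesssim R,\qquad d(g,g')\lesssim R^{1/(\beta\gamma)} .$$

Let $Z_0,\dots,Z_k\ni g$ be the descending path of blocks. For $i\ge1$ the maps $\Phi_{Z_i}$ and $\xi_{Z_i}$ vanish at $h$. Therefore $\|\Phi_{Z_i}(g)\|\le D$, and $d(g,P_{Z_i})<R$ if $Z_i$ is marked. Move $g$ by less than $R$ to the entrance of the first marked $Z_i$, $i\ge1$, if there is one. We obtain a point in a block $Z_l$ such that $Z_1,\dots,Z_l$ are unmarked. At this point all the maps $\Phi_{Z_i}$, $i\ge1$, are $O(R)$, and climbing preserves this property.

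If $l\le2$, then at most two climbs lead to $Z_0$. If $l>2$, climb twice, to $e\in P_{Z_l}$ and then to $e'\in P=P_{Z_{l-1}}$. Since $Z_1,\dots,Z_l$ are unmarked, some path of length less than $R$ joins $P_{Z_l}$ to $Z_0$. It meets $P$ at a point $z$. As $\rho_P$ is $1$-Lipschitz and constant on $P_{Z_l}$, we have $d_T(\rho_P(e),z)<R$. Hence $d(e',z)\lesssim R$, and $e'$ is within $O(R)$ of $Z_0$. This proves the claim.

Find $h'\in Z_0$ in the same way and apply Step 1 to $g',h'$. We get $d(g,h)\lesssim(D\log D)^{1/(\beta\gamma)}$. Adding the summand $g\mapsto\delta_g$ to $\Phi\oplus\Xi$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{embed}]
By Lemma \ref{amalgam}, $A$ is undistorted in $G$, so $\alpha_p(G)\le\alpha_p(A)$.

For $\frac12\le\gamma<1$, every simplicial tree has a Lipschitz embedding into a Hilbert space with exponent $\gamma$ \cite{GK}. Indeed, send a vertex to $\sum_kk^{\gamma-1/2}\delta_{e_k}$, where $e_1,e_2,\dots$ are the edges on its path to a root. In particular $\alpha_p(F)=1$, and Lemma \ref{amalgam} for free products gives $\alpha_p(Y_i)\ge\alpha_p(A)$.

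Collapsing the cosets of $K$ in the Cayley graph of $Y_i=K*F$ produces a simplicial tree. By Lemma \ref{retract}, its metric dominates $d_T$ on every coset of $E$. So we may add an embedding of this tree to any embedding of $Y_i$. The hypotheses of Lemma \ref{amalgam} then hold for all positive $\beta<\alpha_p(A)$ and $\gamma<1$. Thus $\alpha_p(G)\ge\alpha_p(A)$.
\end{proof}

\section{Groups with a prescribed pair of compressions}\label{s5}

Fix $p>2$. Use the lattice $A$ of Section \ref{s3}, with $S$ given by Lemma \ref{S} for $\delta=1/p$. Fix parameters $\alpha,\nu$ of one of two kinds:
\begin{itemize}
\item[\bf(I)] $\frac12\le\alpha\le1$ and $\nu=\alpha-\frac12$;
\item[\bf(II)] $\alpha=1$ and $\nu\ge\frac12$.
\end{itemize}
Put $N=|I|$ and $\lambda=N^\nu\log^2N$.

\begin{definition}
An \emph{ordinary step} is any nonzero $x\in A$, at cost $(\lambda\cN(x))^{1/\alpha}$. A \emph{special step} is a vector $v\in\pm V$, at cost $\lambda\cN(v)$. Let $|x|$ be the least total cost of a sequence of steps with sum $x$.
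\end{definition}

\begin{lemma}\label{length}\strut
\begin{itemize}
\item[(1)] $\lambda\cN(x)\le|x|\le(\lambda\cN(x))^{1/\alpha}$.
\item[(2)] $\sum_{x\ne0}e^{-|x|}\to0$ as $m\to\infty$.
\item[(3)] $|e_j|\gap n^{(\nu+1/2-1/p)/\alpha}$ for every $j\in J$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Every step $x$ costs at least $\lambda\cN(x)$, and $\cN$ is subadditive.

(2) By summing a geometric series, it is enough to show that the sum of $e^{-\mathrm{cost}}$ over single steps tends to zero. The special steps contribute at most $4Ne^{-\log^2N}$. An ordinary step with $\|x\|_2^2=t$ costs at least
$$N^{1-1/(2\alpha)}t^{1/(2\alpha)}\log^2N\ge\min\{t,\sqrt{Nt}\}\log^2N .$$
The number of such steps is at most $(2N+1)^t$, and also at most $(2\sqrt t+1)^N$. The first bound handles $t\le N$ and the second handles $t>N$.

(3) For $\alpha=1$ use (1) and Lemma \ref{lattice}(a). In case (I) the exponent equals $1-\frac1{p\alpha}$. Write $e_j$ as a sum of ordinary steps $x_1,x_2,\dots$ and $r$ special steps, and apply Lemma \ref{lattice}(b) to each $x_k$.

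If some $x_k'$ has a nonzero component on $J$, then $\cN(x_k)\gap n^{1/2-1/p}$. That step alone has the required cost.

Otherwise, note that modulo $2$ the $J$-component of each vector in $V$ is zero or a row of $S$. So $e_j$ is congruent modulo $2$ to a sum of $\lap r+\sum_k\cN(x_k)^2$ rows. By Lemma \ref{S}(2),
$$r+\sum_k\cN(x_k)^2\gap n^{1-1/p}.$$
If $r\gap n^{1-1/p}$, then the special steps cost $\gap n^{1-1/p}\ge n^{1-1/(p\alpha)}$. If the other term dominates, we use $1/\alpha\le2$. The ordinary steps then cost at least
$$\Bigl(\lambda^2\sum_k\cN(x_k)^2\Bigr)^{1/(2\alpha)}\gap n^{(\nu+1/2-1/(2p))/\alpha},$$
which is again enough.
\end{proof}

\begin{theorem}\label{pairs}
If $\tau_p(b)\le a\le b\le1$ and $b\ge0$, then some infinite finitely generated group has $\alpha_2=a$ and $\alpha_p=b$.
\end{theorem}

\begin{proof}
Let $A_\infty$ be the direct sum of the groups $(A,|\cdot|)$ over a sparse sequence of values of $m$, with the sum of the length functions. By Lemma \ref{length}(2) we can arrange that $\sum_{x\in A_\infty}e^{-|x|}<\infty$. So balls grow at most exponentially. Let $G$ be the group given by Proposition \ref{embed}.

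Since $\lambda\ge m$, an element of $A_\infty$ of length $r$ has $O(\log r)$ nonzero components. Hence the direct sum of uniformly Lipschitz embeddings of the summands has compression at least their common exponent. By (\ref{Psi}) and Lemma \ref{length}(1), the maps $\lambda\Psi$ give
$$\alpha_p(G)\ge\alpha .$$

The vectors of $V$ have length $\lap n^\nu$. By Lemmas \ref{lattice}(c) and \ref{length}(3), a Lipschitz map from $A_\infty$ to a Hilbert space sends some pair at distance $\gap n^{(\nu+1/2-1/p)/\alpha}$ to a pair at distance $\lap n^\nu$. Therefore
\begin{equation}\label{upper}
\alpha_2(G)\le\frac{\alpha\nu}{\nu+1/2-1/p}.
\end{equation}

In case (I) the right side is $\tau_p(\alpha)$. By Proposition \ref{lower},
$$\tau_p(\alpha)\le\tau_p(\alpha_p(G))\le\alpha_2(G)\le\tau_p(\alpha).$$
As $\tau_p$ is strictly increasing on $[\frac12,1]$, the group $G$ realizes the pair $(\tau_p(\alpha),\alpha)$.

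In case (II) the map $x\mapsto\lambda x\in\ell_2$ is $1$-Lipschitz, and $|x|\lap n^{1/2-1/p}\|\lambda x\|_2$ by Lemma \ref{lattice}(a). Since $\|\lambda x\|_2\ge n^\nu$ for $x\ne0$, equality holds in (\ref{upper}). As $\nu$ varies we obtain all the pairs $(a,1)$ with $\tau_p(1)\le a<1$. The pair $(1,1)$ is realized by $\Z$.

So, given $a$ and $b$ as in the statement, we have a group $G$ with $\alpha_2(G)=a$ and $\alpha_p(G)\ge b$. With $G_b$ as in (\ref{ads}), the product $G\times G_b$ realizes $(a,b)$.
\end{proof}

Together with Proposition \ref{lower}, this proves Theorem \ref{main1}.

\section{A solvable group with Hilbert space compression zero}\label{s6}

We now take $S$ to be the identity matrix. Then $A$ and $V$ do not depend on $p$. The group $M$ acts freely on $I$ by left multiplication. This action commutes with all the maps $B_u$, so it preserves $V$, and it has $\lap1$ orbits there.

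\begin{lemma}\label{word}
The set $V$ generates $A$. For every $p>2$ the word length satisfies $|x|_V\lap\cN(x)^{2+p/(p-2)}$.
\end{lemma}

\begin{proof}
Both $B$ and $S$ contain an identity block. So for each $i'\in I_{u-1}$ there is $i\in I_u$ with $e_{i'}=me_i-v_i$. By descending induction,
$$|e_i|_V\le2m^{L-u}=2c_u^{p/(p-2)}\qquad(i\in I_u).$$
Now apply Lemma \ref{lattice}(b).
\end{proof}

Write $A_k,V_k,M_k$ for the objects with $m=2^k$, $k\ge k_0$, and put
$$\lambda_k=\bigl\lceil\exp(m\sqrt{\log m})\bigr\rceil .$$
Then $\lambda_k=n^{o(1)}$, while every factor hidden in the symbol $\lap$ is $O(\lambda_k)$. For large $k_0$ the intervals $W_k=[\lambda_k,2\lambda_k]$ are disjoint, and $V_k$ has at most $\lambda_k$ orbits.

Let $A_\infty=\bigoplus_kA_k$. Choose a function $f\colon\Z\to A_\infty$ that lists representatives of the orbits in $V_k$ at points of $W_k$, for every $k$, and vanishes elsewhere.

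Let $\Lambda$ and $Q$ be two copies of $\Z/2\wr\Z$. The group $\Lambda$ acts on each $A_k$ through its quotient $M_k$, and so acts on the values of functions in $A_\infty^\Z$. The group $Q$ acts on $A_\infty^\Z$ by shifts and sign changes. These actions commute. The product $\Lambda\times Q$ also acts on the group ring $\Z[\Lambda\times\Z]$, through its quotient $\Lambda\times\Z$. Let $G$ be the subgroup of
$$\bigl(A_\infty^\Z\oplus\Z[\Lambda\times\Z]\bigr)\rtimes(\Lambda\times Q)$$
generated by $\Lambda\times Q$ and the element $\mathbf f=(f,1)$. It is finitely generated and solvable of derived length at most $3$.

\begin{theorem}\label{solv}
We have $\alpha_2(G)=0$, and $\alpha_p(G)>0$ for every $p>2$.
\end{theorem}

\begin{proof}
Let $\cD$ be the group of pairs $(2x,0)$, where $x\colon\Z\to A_\infty$ has finite support. Subtracting from $\mathbf f$ its image under the sign change at $y$ gives $(2f(y)\delta_y,0)$. Conjugating by a shift and by an element of $\Lambda$, we find that
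\begin{equation}\label{cost}
(2v\delta_y,0)\ \text{ has length }O(\lambda_k+|y|)\ \text{ in }G\qquad(v\in V_k).
\end{equation}
In particular $\cD\subset G$.

An element $g\in G$ has a component $\mu\in\Lambda$, and a component in $Q$ consisting of signs $\eta\colon\Z\to\{\pm1\}$ and a position $s\in\Z$. Its remaining component has the form $(F,\zeta)$, where
$$F=\zeta f+2x$$
and $x$ has finite support. Put also $\tilde x=\eta F-\zeta f$, which has finite support as well. Right multiplication by the generators has the following effects.
\begin{itemize}
\item The generators of $\Lambda$ change none of $x,\tilde x,s$.
\item The shift of $Q$ changes $s$ by $1$, and preserves $x$ and $\tilde x$.
\item The sign generator of $Q$ preserves $x$ and $s$, and changes $\tilde x$ only at $s$.
\item The generator $\mathbf f$ preserves $\tilde x$ and $s$, and changes each $x(y)$ by $0$ or $-\mu f(y-s)$.
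\end{itemize}

The quotient $G/\cD$ is the fibre product, over $\Z$, of $\Z\wr(\Lambda\times\Z)$ and $Q$. It is undistorted in their direct product: first write down the component in the wreath product, and then correct the signs. The group $\Z/2\wr\Z$ has positive Hilbert space compression \cite{Te}, and wreath products preserve this property \cite[Theorem 1.1]{Li}. So there is a Lipschitz map $\Theta_0$ from $G/\cD$ to a Hilbert space with a positive exponent.

Fix $p>2$. Let $x_k(y)$ be the $A_k$-component of $x(y)$, and let $\Psi_k$ be the map (\ref{Psi}) for $A_k$. Define
\begin{align*}
\Theta_1(g)&=\bigoplus_y|y-s|^{1/4}\bigl(\delta_{\tilde x(y)}-\delta_0\bigr),\\
\Theta_2(g)&=\bigoplus_{k,y}k^{-1}\operatorname{dist}(y-s,W_k)^{1/4}\bigl(\delta_{x_k(y)}-\delta_0\bigr),\\
\Theta_3(g)&=\bigoplus_{k,y}\lambda_k^{-2}\,\Psi_k(x_k(y)).
\end{align*}
The first two are Hilbert sums, and the third is an $\ell_p$-sum.

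All three maps are Lipschitz. In $\Theta_1$ and $\Theta_2$ a generator changes a Dirac vector only where its coefficient vanishes, and the effect of the shift is bounded because $\sum_jj^{-3/2}<\infty$. The map $\Theta_3$ is changed only by $\mathbf f$. For each $k$, that generator changes at most $\lambda_k$ values $x_k(y)$, each by an element of $\pm V_k$. By Lemma \ref{lattice}(a) the total change is $\lesssim\sum_k\lambda_k^{-1+1/p}<\infty$.

Let $\Theta$ be the direct sum of $\Theta_0,\dots,\Theta_3$, and suppose that $\|\Theta(g)-\Theta(g')\|\le D$, where $D\ge2$. We show that $d(g,g')\le D^{O(1)}$. By the choice of $\Theta_0$, we can move $g'$ a distance $D^{O(1)}$ so that it has the same image in $G/\cD$ as $g$. Since $\Theta$ is Lipschitz, we may assume this from the start.

The two elements then have the same $\mu,\eta,s,\zeta$. Their functions $x$ differ by some $z$, and their functions $\tilde x$ differ by $2\eta z$. Suppose that $z_k(y)\ne0$. The map $\Theta_1$ gives $|y-s|\le D^4$, and $\Theta_2$ gives $\operatorname{dist}(y-s,W_k)\le(kD)^4$. Thus $\lambda_k\le D^4+(kD)^4$, and so $\lambda_k\le D^{O(1)}$. The map $\Theta_3$ gives $\cN(z_k(y))\lesssim\lambda_k^2D$. By Lemma \ref{word}, $|z_k(y)|_{V_k}\le D^{O(1)}$.

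The element $g^{-1}g'\in\cD$ has the value $\pm2\mu^{-1}z(y)$ at $y-s$. It is therefore a product of $D^{O(1)}$ elements of the form (\ref{cost}) and their inverses, each of length $D^{O(1)}$. This proves that $\alpha_p(G)>0$.

Finally, embed $A_k$ in $G$ by $a\mapsto(2a\delta_0,0)$. By (\ref{cost}), the vectors of $V_k$ have length $n^{o(1)}$ in $G$. For $j\in J$, the map $\Theta_3$ with $p=4$ and Lemma \ref{lattice}(a) show that $e_j$ has length at least $n^{1/4-o(1)}$. By Lemma \ref{lattice}(c), every Lipschitz map from $G$ to a Hilbert space sends some pair at distance at least $n^{1/4-o(1)}$ to a pair at distance at most $n^{o(1)}$. Hence $\alpha_2(G)=0$.
\end{proof}

Two problems remain open.

\begin{qn}
Which of the pairs in Theorem \ref{main1} are realized by amenable groups? In particular, is there an amenable group with $\alpha_2=0$ and $\alpha_p=\frac12$?
\end{qn}

\begin{qn}
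Which pairs $(\alpha_p(G),\alpha_{p'}(G))$ occur when $2<p<p'$?
\end{qn}

\begin{thebibliography}{NPSS}

\bibitem[ADS]{ADS} G. Arzhantseva, C. Dru\c tu, M. Sapir, \emph{Compression functions of uniform embeddings of groups into Hilbert and Banach spaces}, J. Reine Angew. Math. 633 (2009), 213--235.

\bibitem[Au]{Au} T. Austin, \emph{Amenable groups with very poor compression into Lebesgue spaces}, Duke Math. J. 159 (2011).

\bibitem[ANP]{ANP} T. Austin, A. Naor, Y. Peres, \emph{The wreath product of $\Z$ with $\Z$ has Hilbert compression exponent $\frac23$}, Proc. Amer. Math. Soc. 137 (2009).

\bibitem[BG]{BG} Y. Bartal, L.-A. Gottlieb, \emph{Approximate nearest neighbor search for $\ell_p$-spaces $(2<p<\infty)$ via embeddings}, arXiv:1512.01775.

\bibitem[BZ]{BZ} J. Brieussel, T. Zheng, \emph{Speed of random walks, isoperimetry and compression of finitely generated groups}, Ann. of Math. 193 (2021), 1--105.

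\bibitem[GK]{GK} E. Guentner, J. Kaminker, \emph{Exactness and uniform embeddability of discrete groups}, J. London Math. Soc. 70 (2004).

\bibitem[Li]{Li} S. Li, \emph{Compression bounds for wreath products}, Proc. Amer. Math. Soc. 138 (2010); arXiv:0907.5017.

\bibitem[MN]{MN} M. Mendel, A. Naor, \emph{Metric cotype}, Ann. of Math. 168 (2008).

\bibitem[NP]{NP} A. Naor, Y. Peres, \emph{$L_p$ compression, traveling salesmen, and stable walks}, Duke Math. J. 157 (2011).

\bibitem[NPSS]{NPSS} A. Naor, Y. Peres, O. Schramm, S. Sheffield, \emph{Markov chains in smooth Banach spaces and Gromov-hyperbolic metric spaces}, Duke Math. J. 134 (2006).

\bibitem[NR]{NR} A. Naor, K. Ren, \emph{Euclidean embedding, randomized clustering, and Lipschitz extension for finite and doubling subsets of $L_p$ when $p>2$}, arXiv:2502.10543.

\bibitem[NN]{NN} B. H. Neumann, H. Neumann, \emph{Embedding theorems for groups}, J. London Math. Soc. 34 (1959).

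\bibitem[Ol]{Ol} A. Yu. Olshanskii, \emph{Distortion functions for subgroups}, in Geometric Group Theory Down Under, de Gruyter, 1999.

\bibitem[OO]{OO} A. Yu. Olshanskii, D. Osin, \emph{A quasi-isometric embedding theorem for groups}, Duke Math. J. 162 (2013).

\bibitem[Te]{Te} R. Tessera, \emph{Asymptotic isoperimetry on groups and uniform embeddings into Banach spaces}, Comment. Math. Helv. 86 (2011), 499--535.

\bibitem[Ve]{Ve} R. Vershynin, \emph{High-Dimensional Probability}, Cambridge University Press, 2018.

\end{thebibliography}

\end{document}
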